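# Recovering a global field from the K-theory of its adele class space and from its metabelian Galois group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-theory of the adele class space of a global field, as a module over the idele class group, determines the field. Periodic cyclic homology does not. The method also shows that a global field is determined by the maximal metabelian quotient of its absolute Galois group. More generally, every isomorphism of $(m+1)$-step solvable Galois groups is induced at level $m$ by a field isomorphism. This answers two questions of Saïdi and Tamagawa.

## 1. Introduction

### 1.1. The adele class space

Let $K$ be a global field with adele ring $\mathbb A$ and idele class group $C_K$. Connes' adele class space [Co] is described by the C\*-algebra $C_0(\mathbb A)\rtimes K^\times$. Put
$$M_K=\mathrm K_0(C_0(\mathbb A)\rtimes K^\times)\oplus \mathrm K_1(C_0(\mathbb A)\rtimes K^\times).$$
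The ideles act on $M_K$ with open stabilizers, and $K^\times$ acts trivially. So $M_K$ is a module over $W_K=C_K/C_K^0$, where $C_K^0$ is the identity component. For a function field $W_K=C_K$. For a number field $W_K=G_K^{\rm ab}$, and we write $W_K^+$ for its quotient by the finite subgroup generated by the complex conjugations.

How much arithmetic do the homological invariants of this space contain? Meyer [Me] computed its periodic cyclic homology as a representation of $C_K$, and partly computed $M_K$. For an imaginary quadratic field, the periodic cyclic homology is the smooth regular representation of $W_K$ plus a trivial representation that depends only on the roots of unity. The fields $\mathbb Q(\sqrt{-7})$ and $\mathbb Q(\sqrt{-11})$ have isomorphic groups $W_K$ [On, AS], so this invariant cannot distinguish them.

The known rigidity theorems use other data. Cornelissen, de Smit, Li, Marcolli and Smit [CSLMS] recover $K$ from $G_K^{\rm ab}$ together with all abelian $L$-series. Kubota and Takeishi [KT] recover a number field from its Bost–Connes algebra. Bruce and Takeishi [BT1, BT2] recover it from $C_0(\mathbb A)\rtimes K^\times$. These C\*-algebraic results use the ideal structure, from which the set of primes can be read off.

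We show that the module $M_K$ suffices, without ideals, order or traces.

**Theorem A.** *Let $K,L$ be global fields. Let $\psi:W_K\to W_L$ be an isomorphism of topological groups, and suppose that there is a $\psi$-equivariant isomorphism of abelian groups $M_K\to M_L$. Then $K\cong L$. More precisely, there is a unique field isomorphism $\sigma:K\to L$ such that:*

- *for function fields, $\psi=\sigma_*^{u}$ with $u=\pm1$;*
- *for number fields, $\psi$ descends to $W_K^+\to W_L^+$ and equals $\sigma_*^u$ there, with $u\in\widehat{\mathbb Z}^\times$.*

Here $\sigma_*$ is the map induced by $\sigma$, and $\sigma_*^u(g)=\sigma_*(g)^u$. We do not determine which exponents $u$ occur.

### 1.2. The metabelian Galois group

Let $K^{(m)}$ be the maximal $m$-step solvable extension of $K$, and let $G_K^{(m)}=\mathrm{Gal}(K^{(m)}/K)$. The Neukirch–Uchida theorem says that the absolute Galois group $G_K$ determines $K$ [NSW, Ch. XII], [Uc]. Its abelian and two-step nilpotent quotients do not [On, KP].

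For number fields, Saïdi and Tamagawa [ST] proved that $G_K^{(3)}$ determines $K$. They also proved that an isomorphism at level $m+3$ is induced at level $m$ by a field isomorphism. They asked whether $G_K^{(2)}$ determines $K$, and whether $m+3$ can be lowered. Mao [Ma] recently lowered it to $m+2$, which leaves the first question open. Karshon and Shusterman [KS] recover $K$ from the maximal pro-$\ell$-by-cyclotomic quotient of $G_K$. They also mention work in progress by Pop and Topaz, which I have not seen and which may overlap with the next theorem.

**Theorem B.** *Let $K,L$ be global fields, let $m\ge1$, and let $\tau:G_K^{(m+1)}\to G_L^{(m+1)}$ be an isomorphism of profinite groups. Then there is a field isomorphism $\sigma_m:K^{(m)}\to L^{(m)}$ with $\sigma_m(K)=L$ such that the induced map $G_K^{(m)}\to G_L^{(m)}$ is $g\mapsto\sigma_mg\sigma_m^{-1}$. The restriction $\sigma_m|_K$ is unique. In particular,*
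$$G_K^{(2)}\cong G_L^{(2)}\iff K\cong L .$$

The two quadratic fields above show that $m+1$ cannot be replaced by $m$ in this statement.

### 1.3. Method

Both proofs recover the decomposition groups in an abelian Galois group. We fix a prime $\ell$ and twist by a character $\chi$ of order prime to $\ell$. The mod $\ell$ cohomology of suitable pro-$\ell$ subgroups then detects whether $\chi$ is trivial at a given place.

For Theorem A this is a fixed point argument in the style of P. A. Smith, combined with Meyer's filtration by ramification. For Theorem B it is a variant of Neukirch's Brauer group method. Section 3 shows that the decomposition groups alone, without Frobenius elements, determine the field.

## 2. Notation and standard facts

Let $J$ be the idele group of $K$, $J_\infty$ its archimedean part, and $\mu$ the group of roots of unity in $K$. For a set $T$ of finite places, $\mathbb A_T$ and $J_T$ are the restricted products over $T$, and $U_T=\prod_{v\in T}\mathcal O_v^\times$. For an idele class character $\chi$ of finite order, $\chi_v$ is its restriction to $K_v^\times$ and $K_\chi$ is the associated cyclic extension.

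We use class field theory, Chebotarev's theorem, and the Grunwald–Wang theorem [AT, Ch. X] in the following form.

**(GW1)** Finite order characters of $K_v^\times$, prescribed at finitely many places, are the components of an idele class character of finite order. If their orders divide an odd prime $\lambda$, the global character can be chosen of order dividing $\lambda$.

**(GW2)** For an odd prime $\ell$, an element of a number field that is everywhere locally an $\ell$-th power is an $\ell$-th power.

If the local characters in (GW1) have order prime to $\ell$, we may take the global one to have order prime to $\ell$, by discarding its $\ell$-part.

For a finite place $v$, let $D_v$ be its decomposition group in $G_K^{\rm ab}$ or in $W_K^+$. By (GW1), $D_v$ is isomorphic to the profinite completion of $K_v^\times$, and
$$D_v\cap D_{v'}=1\qquad(v\neq v').\tag{1}$$
The group $\mathrm{Aut}(K)$ is finite, and by Chebotarev's theorem it acts faithfully on the finite places. Hence a field isomorphism is determined by its effect on the groups $D_v$. This proves the uniqueness assertions in Theorems A and B.

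## 3. From decomposition groups to the field

The first proposition is related to results in [CSLMS] and [Ho], which assume that Frobenius elements are matched.

**Proposition 3.1.** *Let $K,L$ be number fields, and let $\psi$ be a topological isomorphism $W_K\to W_L$ or $W_K^+\to W_L^+$. Assume the following for every sufficiently large prime $\ell$: for each finite place $v$ with $\mu_\ell\subset K_v$, there is a finite place $w$ of $L$ such that $\psi(D_v)$ and $D_w$ have the same prime-to-$\ell$ part. Then $\psi=\sigma_*^u$ for a field isomorphism $\sigma:K\to L$ and some $u\in\widehat{\mathbb Z}^\times$.*

*Proof.* Fix a large $\ell$. Let $\Omega/\mathbb Q$ be a finite Galois extension containing $K$, $L$ and $\mu_\ell$. Let $\Delta$ be its Galois group, and put $\Delta_F=\mathrm{Gal}(\Omega/F)$. Choose a prime $\lambda\nmid2\ell|\Delta|$, and write $V_F=W_F/W_F^\lambda$ additively. The norm maps $n_F:V_\Omega\to V_F$ are surjective. Since $\lambda$ is odd, $\psi$ induces an isomorphism $V_K\to V_L$.

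*Step 1. Let $a,a'\in\mathbb F_\lambda^\times$ and $g,g'\in\Delta$. The map $a\,n_Fg-a'n_Fg'$ is zero if $a=a'$ and $\Delta_Fg=\Delta_Fg'$. Otherwise it has infinite image.*

For a place $w$ above a prime $p$ that splits completely in $\Omega$, let $x_w$ be the class of the idele equal to $p$ at $w$ and to $1$ elsewhere. By (GW1), the elements $x_w\in V_F$ are linearly independent. For such a place $\mathfrak P$ of $\Omega$, the map in question sends $x_{\mathfrak P}$ to $a\,x_{g\mathfrak P|F}-a'x_{g'\mathfrak P|F}$. The two places agree exactly when $\Delta_Fg=\Delta_Fg'$. Varying $p$ proves the claim.

*Step 2. For each $x\in V_\Omega$ there is a pair $(a,g)$ with $\psi n_Kx=a\,n_Lgx$.*

There are finitely many pairs, so it suffices to prove this modulo an arbitrary open subgroup $V'\subset V_L$. Modulo $V'$, the maps $\psi n_K$ and $n_Lg$ all factor through one finite quotient of $V_\Omega$. Choose a place $\mathfrak P$ of $\Omega$, above a completely split prime $p\ne\ell$, which is unramified in this quotient and whose Frobenius is the image of $x$.

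Put $v=\mathfrak P|_K$. Then $\mu_\ell\subset K_v=\mathbb Q_p$, so the hypothesis supplies a place $w$. The group $D_w$ contains $\mathbb Z_p^2$, so $w\mid p$. Thus $w=g\mathfrak P|_L$ for some $g$. The maps $\psi n_K$ and $n_Lg$ carry $D_{\mathfrak P}$ onto the same subgroup of $V_L$. Hence $\psi n_Kx$ and $n_Lgx$ generate the same subgroup of $V_L/V'$.

*Step 3. Construction of $\sigma$.*

By Step 2, $V_\Omega$ is the union of the finitely many subgroups $\ker(\psi n_K-a\,n_Lg)$. By B. H. Neumann's covering lemma, those of infinite index may be omitted. By Step 1, at most one of the distinct maps $a\,n_Lg$ gives a subgroup of finite index. Therefore $\psi n_K=a\,n_Lg$ for a single pair $(a,g)$.

For $h\in\Delta$, Step 1 now gives
$$h\in\Delta_K\iff n_Kh=n_K\iff n_Lgh=n_Lg\iff ghg^{-1}\in\Delta_L.$$
So $\sigma=g|_K$ is an isomorphism $K\to L$, and $\psi=a\sigma_*$ on $V_K$.

Distinct places have distinct decomposition groups in $V_L$, by (GW1). Hence $w=\sigma v$ in the hypothesis. An isomorphism is determined by its value on one place above a completely split prime, so $\sigma$ does not depend on $\lambda$. For two values of $\ell$ we may use the same $\lambda$, so $\sigma$ does not depend on $\ell$ either.

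*Step 4. The exponent.*

Let $\chi$ be a character of the target of $\psi$. Put $\chi'=\chi\psi$, $\chi''=\chi\sigma_*$ and $F=K_{\chi'}K_{\chi''}$. Take $\ell$ large, prime to the order of $\chi$, and unramified in $F/\mathbb Q$. For every finite $v$ with $\mu_\ell\subset K_v$, we have $\chi'_v=1$ if and only if $\chi''_v=1$. Since $F\cap K(\mu_\ell)=K$, every element of $\mathrm{Gal}(F/K)$ is the Frobenius of such a place. Thus $\ker\chi'=\ker\chi''$.

It follows that the automorphism $\theta$ dual to $\sigma_*^{-1}\circ\psi$ preserves every cyclic subgroup of the character group. Write a finite subgroup as $\langle x\rangle\oplus Y$ with $x$ of maximal order. Comparing $\theta x$, $\theta y$ and $\theta(x+y)$ for $y\in Y$ shows that $\theta$ is multiplication by an integer on this subgroup. Hence $\theta$ is multiplication by some $u\in\widehat{\mathbb Z}^\times$. ∎

The function field argument follows Uchida's idea [Uc] of recovering addition from multiplication, valuations and principal units.

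**Proposition 3.2.** *Let $K,L$ be global function fields. Let $\psi:C_K\to C_L$ be a topological isomorphism and $\varphi$ a bijection of places with $\psi(K_v^\times)=L_{\varphi v}^\times$ for all $v$. Then $\psi=\sigma_*^{u}$ for a field isomorphism $\sigma$ and $u=\pm1$. If $\psi$ preserves degrees, then $u=1$.*

*Proof.* The map $\psi$ preserves the maximal compact subgroups, which are the kernels of the degree maps. After composing with inversion, we may assume that it preserves degrees. The isomorphisms $K_v^\times\to L_{\varphi v}^\times$ then preserve units and valuations. They preserve torsion subgroups, hence the orders of the residue fields, and hence the pro-$p$ groups of principal units.

Their product is an isomorphism of idele groups lifting $\psi$. It restricts to an isomorphism $\sigma:K^\times\to L^\times$ and induces multiplicative isomorphisms $\sigma_v$ of the residue fields. We claim that
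$$\sigma(h)+\sigma(1-h)=1\qquad(h\in K\setminus\{0,1\}).\tag{2}$$

Suppose first that $h$ is nonconstant and has only simple zeros. The functions $\sigma(h)$ and $1-\sigma(1-h)$ have the same polar divisor. At a zero $v$ of $h$, the element $1-h$ is a principal unit, so $1-\sigma(1-h)$ vanishes at $\varphi v$. Thus $(1-\sigma(1-h))/\sigma(h)$ has no poles and is constant. Evaluating at the image of a zero of $1-h$ shows that the constant is $1$.

Every nonzero residue $a$ at a place $v$ is the value of such an $h$. Indeed, fix $v'\neq v$, let $R$ be the ring of functions regular outside $v'$, and choose $h_0$ with $h_0(v)=a$. The ray class of $h_0R$ modulo $v$ contains a prime ideal, and this ideal has a generator $h$ with $h(v)=a$.

Therefore $\sigma_v(a)+\sigma_v(1-a)=1$ for all $v$ and all $a\neq0,1$. For arbitrary $h$, equation (2) now holds modulo almost every place, so it holds.

Since also $\sigma(-1)=-1$, setting $\sigma(0)=0$ gives a field isomorphism. As $K^\times$ is dense in each $K_v^\times$, we get $\psi=\sigma_*$. ∎

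## 4. K-theory localized at a character

Fix a prime $\ell\nmid|\mu|$. If $K$ has characteristic $p>0$, take $\ell=p$. For number fields $\ell$ is odd. Let $k=\overline{\mathbb F}_\ell$, let $\Lambda$ be its ring of Witt vectors, and put $\overline M=M_K\otimes_{\mathbb Z} k$.

Let $\mathcal X$ be the group of continuous characters $W_K\to k^\times$. They have finite order prime to $\ell$. Call $\chi\in\mathcal X$ *generic* if $K_\chi\not\subset K(\mu_\ell)$. All but finitely many $\chi$ are generic. For function fields, generic means nontrivial. Put
$$P(\chi)=\{v\text{ finite}:\chi_v\ne1\}.$$

For a module $N$ over the abstract group ring $\Lambda[J]$, let $N_\chi$ be its localization at the kernel of $\chi:\Lambda[J]\to k$. Localization is exact and commutes with direct limits and with homology of subgroups of $J$. If $\chi(g)\ne1$, then $1-g$ is invertible on $N_\chi$.

Write $\mathcal D(X,R)$ for the locally constant, compactly supported functions $X\to R$, and put $\mathcal D(X)=\mathcal D(X,k)$. Let $\varepsilon:J\to\{\pm1\}$ be the product of the signs at the real places. For a partition $P\sqcup Q\sqcup\Sigma$ of the finite places with $|\Sigma|\le1$, define the $J$-modules
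$$B(P,Q)=\mathcal D(J_P\times\mathbb A_Q)\otimes\varepsilon,\qquad B_\Lambda(P,Q)=\mathcal D(J_P\times\mathbb A_Q,\Lambda)\otimes\varepsilon .$$
The group $J_\Sigma$ acts trivially on them.

Let $E_\Sigma\subset K^\times$ consist of the elements that are units at all places of $P\cup Q$, and let $r$ be the rank of $E_\emptyset$. The rank of $E_\Sigma$ is $r+|\Sigma|$ for number fields and $0$ for function fields.

**Lemma 4.1.** *If $\chi$ is generic and $P\supset P(\chi)$, then $E_\Sigma\otimes\mathbb Z_\ell$ injects into the pro-$\ell$ part of $U_P$.*

*Proof.* For function fields this group is trivial. For number fields, take a nonzero element. For some $n$, its image in $E_\Sigma/E_\Sigma^{\ell^n}$ is represented by an element $a$ that is not an $\ell^n$-th power in $K$. Since $\ell$ is odd, $a$ is not an $\ell^n$-th power in $K'=K(\mu_{\ell^n})$ either.

Also $K'K_\chi\ne K'$, because $\chi$ is generic and $[K':K(\mu_\ell)]$ is a power of $\ell$. A group is not the union of two proper subgroups, so some element of $G_{K'}$ acts nontrivially on both $K_\chi$ and $a^{1/\ell^n}$. Chebotarev's theorem gives $v\in P(\chi)$ at which $a$ is not an $\ell^n$-th power. ∎

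**Lemma 4.2.** *Let $\chi$ be generic and $P\supset P(\chi)$. Put $B=B(P,Q)$, and let $s$ be the rank of $E=E_\Sigma$.*

*(a) $H_j(K^\times,B)=0$ for $j\neq s$.*

*(b) If $c\in U_{P\cup Q}$ has order $\ell$ and $c_v\ne1$ for some $v\in P$, then $H_s(K^\times,B)$ is free over $k[\langle c\rangle]$.*

*(c) If $\chi$ and $\varepsilon$ agree on $J_\infty$, then $H_s(K^\times,B)$ contains $\mathcal D(\overline W)\otimes\chi$, where $\overline W=J/\overline{K^\times J_\infty J_\Sigma U_Q}$.*

*(d) The reduction map $H_s(K^\times,B_\Lambda(P,Q))\to H_s(K^\times,B)$ is surjective.*

*Proof.* Write $\mathrm{Ind}$ for compact induction. The $\mathcal O_v^\times$-invariant functions in $\mathcal D(K_v)$ have the characteristic functions of the fractional ideals as a basis. This gives an exact sequence
$$0\to\mathrm{Ind}_{\mathcal O_v^\times}^{K_v^\times}k\to\mathcal D(K_v)\to\mathrm{Ind}_{\mathcal O_v^\times}^{K_v^\times}\big(\mathcal D(\mathcal O_v^\times)/k\big)\to0.$$
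Put $J^\circ=J_\infty J_\Sigma U_{P\cup Q}$. This is an open subgroup with $J^\circ\cap K^\times=E$. Tensoring the local filtrations over $v\in Q$ gives an exhaustive filtration $0=B_{-1}\subset B_0\subset B_1\subset\cdots$ of $B$ with
$$B_n/B_{n-1}=\bigoplus_{T\subset Q,\ |T|=n}\mathrm{Ind}_{J^\circ}^JN_T,\qquad N_T=\varepsilon\otimes\mathcal D(U_P)\otimes\bigotimes_{v\in T}\mathcal D(\mathcal O_v^\times)/k .$$
We have $E\cong\mu\times\mathbb Z^s$ with $|\mu|$ invertible in $k$. Shapiro's lemma and Poincaré duality therefore give
$$H_j(K^\times,\mathrm{Ind}_{J^\circ}^JN_T)=\mathrm{Ind}_{K^\times J^\circ}^J\,H^{s-j}(E,N_T).\tag{3}$$

The action of $E$ on $N_T$ extends to its profinite completion $\widehat E=E_\ell\times E'$. Here $E_\ell=E\otimes\mathbb Z_\ell$, and $E'$ has order prime to $\ell$. As $E$ is finitely generated and abelian, $H^*(E,N_T)=H^*(\widehat E,N_T)$.

If a profinite group $H$ embeds in $U_P$, then $\mathcal D(U_P)$ is a coinduced discrete $H$-module. So is its tensor product with any discrete $k[H]$-module, and such modules are injective. By Lemma 4.1 this applies to $H=E_\ell$. Hence $H^i(E,N_T)=0$ for $i>0$. This proves (a), and shows that $H_s(K^\times,B)$ is filtered by direct sums of the modules $\mathrm{Ind}\,N_T^E$.

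In case (b), the group $E_\ell\times\langle c\rangle$ embeds in $U_P$, because $E_\ell$ is torsion free. So $N_T$ and its direct summand $N_T^{E'}$ are injective over this group. Thus $N_T^E$ is injective, equivalently free, over $k[\langle c\rangle]$. The filtration gives (b).

In case (c), the restriction of $\chi\varepsilon^{-1}$ to $J^\circ$ factors through $U_P$. Hence $N_\emptyset\cong\mathcal D(U_P)\otimes\chi$ and $N_\emptyset^E\cong\mathcal D(U_P/\overline E)\otimes\chi$. The group $U_P/\overline E$ is the image of $J^\circ$ in $\overline W$. So the bottom step of the filtration is $\mathcal D(\overline W)\otimes\chi$.

Finally, the same filtration shows that $H_j(E,B)=0$ for $j\ne s$. Hence $B^E=H_s(E,B)$ surjects onto $H_s(K^\times,B)$. Composition with the Teichmüller map $k\to\Lambda$ lifts every element of $B^E$ to $B_\Lambda(P,Q)^E$. This proves (d). ∎

**Lemma 4.3.** *For $P=P(\chi)$ we have $(\mathcal D(\mathbb A_{P\cup Q},\Lambda)\otimes\varepsilon)_\chi\cong B_\Lambda(P,Q)_\chi$, and likewise with coefficients in $k$.*

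*Proof.* The uniformizers generate $K_v^\times$, so for each $v\in P$ we can choose a uniformizer $\pi_v$ with $\chi(\pi_v)\neq1$. The map
$$\delta_v=1-\pi_v:\mathcal D(K_v,\Lambda)\to\mathcal D(K_v^\times,\Lambda)$$
sends $1_{\mathcal O_v}$ to $1_{\mathcal O_v^\times}$. So $\delta=\bigotimes_{v\in P}\delta_v$ defines a $J$-equivariant map between the two modules before localization.

Each $\delta_v$ is bijective on $\mathcal O_v^\times$-invariants. Its composite with the inclusion $\mathcal D(K_v^\times,\Lambda)\subset\mathcal D(K_v,\Lambda)$, in either order, is multiplication by $1-\pi_v$. For a finite set $T\subset P$, consider the submodules whose factors at $P\setminus T$ are $\mathcal O_v^\times$-invariant. On these, $\delta$ becomes an isomorphism after localization. Now take the union over $T$. ∎

**Proposition 4.4.** *Let $\chi$ be generic, let $P=P(\chi)$, and let $Q$ be the set of all other finite places. There is a $J$-equivariant isomorphism*
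$$\overline M_\chi\cong H_r(K^\times,B(P,Q))_\chi .$$

*Proof.* Choose $v\in P$, and write $X=\{x\in\mathbb A:x_v\ne0\}=\mathbb A_\infty\times X_f$. The group $K_v^\times$ acts trivially on the complement of $X$. By the six-term exact sequence, replacing $\mathbb A$ by $X$ does not change $(M_K\otimes\Lambda)_\chi$.

The group $\mu$ acts freely on $X$. So $C_0(X)\rtimes K^\times$ is equivariantly Morita equivalent to $C_0(Z)\rtimes\Gamma$, where $Z=X/\mu$ and $\Gamma=K^\times/\mu$ is free abelian.

The space $Z$ is a real vector bundle of rank $d=\dim\mathbb A_\infty$ over the totally disconnected space $X_f/\mu$. Its compactly supported cohomology is concentrated in degree $d$, and its K-theory in degree $d\bmod2$. Both equal $(\mathcal D(X_f,\mathbb Z)\otimes\varepsilon)^\mu$, since $\varepsilon$ is the orientation character.

As in [Me, §5], we use Kasparov's natural spectral sequence [Ka, 6.10]
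$$E^2_{ij}=H_i(\Gamma,\mathrm K_j(C_0(Z)))\Longrightarrow \mathrm K_{i+j}(C_0(Z)\rtimes\Gamma).$$
Its differentials vanish rationally. Indeed, it is the direct limit of the spectral sequences for the subgroups $\mathbb Z^n\subset\Gamma$. Up to reindexing, each of these computes the compactly supported K-theory of the mapping torus $Z\times_{\mathbb Z^n}\mathbb R^n$, filtered by the skeleta of the $n$-torus. The Chern character identifies it rationally with the corresponding spectral sequence in compactly supported cohomology, which has only one nonzero row.

Tensor with $\Lambda$ and localize at $\chi$. We may again replace $X_f$ by the finite adeles, since $K_v^\times$ acts trivially on the complement. By Lemma 4.3, and because $|\mu|$ is invertible in $\Lambda$, the nonzero rows consist of the modules
$$\mathcal H_i=H_i(K^\times,B_\Lambda(P,Q))_\chi .$$

Apply Lemma 4.2(a),(d) to the long exact sequence of $0\to B_\Lambda\xrightarrow{\ell}B_\Lambda\to B\to0$. We find that every $\mathcal H_i$ is torsion free, that $\mathcal H_i/\ell=0$ for $i\neq r$, and that $\mathcal H_r/\ell=H_r(K^\times,B(P,Q))_\chi$.

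The localized spectral sequence has torsion free terms and degenerates rationally, so it degenerates. Thus $(M_K\otimes\Lambda)_\chi$ has an exhaustive increasing filtration with torsion free quotients $\mathcal H_0,\mathcal H_1,\dots$. Reducing modulo $\ell$ gives the result. ∎

## 5. Proof of Theorem A

The group $W_K$ is compact exactly when $K$ is a number field. In characteristic $p$, its maximal compact subgroup contains $(\prod_v\mathcal O_v^\times)/\mu$ with finite index. So $p$ is the only prime for which $W_K$ has finitely many elements of that order. Hence $K$ and $L$ have the same characteristic.

### 5.1. Number fields

Let $\ell$ be a prime that divides the number of roots of unity of neither field. For a finite place $v$, put
$$Y_v=\{\chi\in\mathcal X:\chi_v=1,\ \chi|_{J_\infty}=\varepsilon\},\qquad Y_v^+=\{\chi\in\mathcal X:\chi_v=1,\ \chi|_{J_\infty}=1\}.$$
By (GW1), $Y_v$ is a coset of $Y_v^+$, and $Y_v\setminus Y_{v'}$ is infinite for $v\ne v'$.

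For $c\in W_K$ of order $\ell$, put
$$S(c)=\{\chi\in\mathcal X:\overline M_\chi\text{ is not free over }k[\langle c\rangle]\}.$$
This set depends only on the module $M_K$. Write $\subset^*$ and $=^*$ for inclusion and equality up to finite sets.

**Proposition 5.1.**

*(i) For every $c$ of order $\ell$, there is a finite place $v$ with $\mu_\ell\subset K_v$ and $S(c)\subset^*Y_v$.*

*(ii) If $c$ is the class of an element of order $\ell$ in $K_v^\times$, with $v$ finite, then $S(c)=^*Y_v$.*

*Proof.* (i) Since $C_K^0$ is divisible, $c$ is represented by an idele $y$ with $y^\ell\in K^\times$. By (GW2) we may arrange that $y^\ell=1$. The archimedean components of $y$ lie in the identity component of $J_\infty$ and may be dropped. Choose $v$ with $y_v\ne1$.

Let $\chi\notin Y_v$ be generic. By Proposition 4.4, $J_\infty$ acts on $\overline M_\chi$ through $\varepsilon$. So $\overline M_\chi=0$ if $\chi|_{J_\infty}\ne\varepsilon$. Otherwise $v\in P(\chi)$, and $\overline M_\chi$ is free by Lemma 4.2(b). Here freeness survives localization because it is equivalent to the vanishing of $H_1(\langle c\rangle,-)$.

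(ii) The argument for (i) gives $S(c)\subset^*Y_v$. Conversely, let $\chi\in Y_v$ be generic. Put $P=P(\chi)$, let $Q$ be its complement, and put $Q'=Q\setminus\{v\}$. Restriction to $x_v=0$ gives an exact sequence
$$0\to B(P\cup\{v\},Q')\to B(P,Q)\to B(P,Q')\to0.$$
Apply $H_n(K^\times\times\langle c\rangle,-)_\chi$, and compute it with the Hochschild–Serre spectral sequence and Lemma 4.2(a).

For the first module, the result vanishes for $n>r$ by Lemma 4.2(b). For the second, it is $H_{n-r}(\langle c\rangle,\overline M_\chi)$.

On the third module $c$ acts trivially. So for every $n\ge r+1$, the result is isomorphic to $H_{r+1}(K^\times,B(P,Q'))_\chi$. This is nonzero by Lemma 4.2(c), because $\overline W$ is compact and the constant functions give a copy of $\chi$.

The long exact sequence shows that $H_j(\langle c\rangle,\overline M_\chi)\neq0$ for large $j$. Hence $\chi\in S(c)$. ∎

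Now let $\psi$ be as in Theorem A. Then $\psi^*S(\psi c)=S(c)$. Let $v$ be a finite place with $\mu_\ell\subset K_v$. Applying Proposition 5.1 to both fields gives places $w$ of $L$ and $v'$ of $K$ with
$$Y_v\subset^*\psi^*Y_w\subset^*Y_{v'}.$$
Hence $v=v'$ and $Y_v=^*\psi^*Y_w$. Since $Y_v^+=\{\eta\in\mathcal X:\eta Y_v=^*Y_v\}$, we obtain
$$Y_v^+=\psi^*Y_w^+.\tag{4}$$

By (GW1), any two of the groups $Y_v^+$ generate the group of all $\chi\in\mathcal X$ that are trivial on $J_\infty$. By symmetry, and by varying $\ell$, we see that $\psi^*$ matches the characters of $W_L^+$ with those of $W_K^+$. So $\psi$ descends to an isomorphism $W_K^+\to W_L^+$.

Equation (4) says that $\psi(D_v)$ and $D_w$ have the same prime-to-$\ell$ part in $W_L^+$. Proposition 3.1 completes the proof.

### 5.2. Function fields

Here $\ell=p$, $r=0$ and $\varepsilon=1$. By Lemma 4.3 and Proposition 4.4,
$$\overline M_\chi\cong H_0(K^\times,\mathcal D(\mathbb A))_\chi\qquad(\chi\neq1).$$
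For $c\in C_K$, let $I(c)$ be the subgroup of $C_K$ that acts trivially on $\overline M_\chi/(c-1)\overline M_\chi$ for all $\chi\ne1$.

Let $U_v^1$ be the group of principal units at $v$, and put $U_K^1=\prod_vU_v^1$. This torsion free group embeds with finite index in the maximal pro-$p$ subgroup of $C_K$.

**Proposition 5.2.** *If $c\in U_K^1$ and $c_v\neq1$, then $K_v^\times\subset I(c)$. If moreover $c\in U_v^1$, then $I(c)=K_v^\times$.*

*Proof.* The closure of $\langle c\rangle$ is isomorphic to $\mathbb Z_p$ and embeds in $\mathcal O_v^\times$. So $\mathcal D(\{x_v\ne0\})$ is coinduced for this group, and $c-1$ is surjective on it. Therefore
$$\mathcal D(\mathbb A)/(c-1)=\mathcal D(\{x_v=0\})/(c-1).$$
The group $K_v^\times$ acts trivially on the right side, which proves the first claim.

Now let $c\in U_v^1$ and $g\in I(c)$. Take $\chi\ne1$ with $\chi_v=1$, and put $P=P(\chi)$ and $\Sigma=\{v\}$. Since $c$ acts trivially on $\{x_v=0\}$, Lemma 4.3 gives
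$$\overline M_\chi/(c-1)\cong H_0(K^\times,B(P,Q))_\chi.$$
Let $\overline W_p$ be the maximal pro-$p$ quotient of the profinite group $\overline W=C_K/K_v^\times U_Q$. The module $\mathcal D(\overline W_p)\otimes\chi$ equals its own localization at $\chi$. By Lemma 4.2(c), it is contained in $\overline M_\chi/(c-1)$. Hence $\chi(g)=1$, and $g$ maps to $1$ in $\overline W_p$.

Let $\xi$ be a character of $C_K/K_v^\times$ of $p$-power order. By (GW1), we can choose $\chi$ above so that $P(\chi)$ contains all places where $\xi$ ramifies. Then $\xi$ factors through $\overline W_p$, so $\xi(g)=1$. Thus all characters of the profinite group $C_K/K_v^\times$ are trivial on $g$, and $g\in K_v^\times$. ∎

Given $v$, choose $1\ne c\in U_v^1$. After replacing $c$ by a power, we have $\psi(c)\in U_L^1$. Then $\psi(K_v^\times)=I(\psi c)$ contains some $L_w^\times$. Likewise $\psi^{-1}(L_w^\times)$ contains some $K_{v'}^\times$. By (1) we have $v=v'$, so $\psi(K_v^\times)=L_w^\times$.

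By symmetry, $v\mapsto w$ is a bijection. Proposition 3.2 completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

### 6.1. Decomposition groups from the metabelian quotient

In this section, $\ell$ is an odd prime different from the characteristics of $K$ and $L$, and $k=\overline{\mathbb F}_\ell$. Let $\mathcal X$ be the group of continuous characters $G_K^{\rm ab}\to k^\times$. Let $\omega\in\mathcal X$ be the mod $\ell$ cyclotomic character, and let $D_v^\perp\subset\mathcal X$ be the annihilator of $D_v$.

Let $H\subset G_K^{\rm ab}$ be a closed subgroup with $G_K^{\rm ab}/H$ pro-$\ell$, and let $F\subset K^{\rm ab}$ be its fixed field. Put
$$\mathcal S(H)=\{\chi\in\mathcal X:H^2(G_F,k(\chi))\ne0\}.$$
Although this is defined using the absolute Galois group of $F$, it is visible in the metabelian quotient of $G_K$.

**Lemma 6.1.** *The set $\mathcal S(H)$ is determined by the profinite group $G_K^{(2)}$ and the subgroup $H$ of its abelianization.*

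*Proof.* Let $R=G_{K^{\rm ab}}$ be the closed commutator subgroup of $G_K$. Since $K^{\rm ab}$ contains all roots of unity, $\mathrm{cd}_\ell R\le1$ [Se, II.3.3]. So the spectral sequence
$$H^i(H,H^j(R,k(\chi)))\Longrightarrow H^{i+j}(G_F,k(\chi))$$
has only the rows $j=0,1$. Consider its differentials
$$d_2^{\,i}:H^i(H,\mathrm{Hom}(R^{\rm ab},k(\chi)))\to H^{i+2}(H,k(\chi)).$$
The group $H^2(G_F,k(\chi))$ vanishes if and only if $d_2^{\,0}$ is surjective and $d_2^{\,1}$ is injective.

Let $\Pi_H$ be the preimage of $H$ in $G_K^{(2)}$. Inflation maps the spectral sequence of $1\to R^{\rm ab}\to\Pi_H\to H\to1$ to the one above. On $E_2$ it is an isomorphism in the rows $j=0,1$. So the maps $d_2^{\,i}$ are also the differentials of this extension, which is defined inside $G_K^{(2)}$. ∎

**Lemma 6.2.** *We have $\mathcal S(H)=\bigcup_v\omega D_v^\perp$, where $v$ runs over the finite places of $K$ with finite local degree in $F$.*

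*Proof.* Write $\chi=\omega\rho$, so that $k(\chi)=\mu_\ell\otimes k(\rho)$. Let $F'/K$ be a finite subextension of $F$.

Take the $\ell$-torsion in the Brauer–Hasse–Noether sequence of $F'K_\rho$, tensor it with $k(\rho)$, and take invariants under $\mathrm{Gal}(F'K_\rho/F')$. This group has order prime to $\ell$, so we get an exact sequence
$$0\to H^2(G_{F'},k(\chi))\to\bigoplus_{v:\ \rho_v=1}\ \bigoplus_{w\mid v}k\to k(\rho)^{G_K}\to0.\tag{5}$$
Here $v$ runs over finite places of $K$ and $w$ over places of $F'$. We have used that $F'/K$ is an $\ell$-extension, so passing to $F'$ does not affect whether $\rho$ is trivial, locally or globally. The last term is zero if $\rho\ne1$. If $\rho=1$, the last map is the sum.

The group $H^2(G_F,k(\chi))$ is the direct limit of the groups on the left. Restriction multiplies local invariants by local degrees, and these are powers of $\ell$.

Suppose that every $v$ with $\rho_v=1$ has infinite local degree in $F$. Each class has only finitely many nonzero invariants, so it dies in a finite subextension. The limit is then zero.

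Suppose instead that some $v$ with $\rho_v=1$ has finite local degree. Choose $F'$ so that the places above $v$ split completely in $F/F'$. By (5) there is a class with a nonzero invariant above $v$; when $\rho=1$, use a second place to make the sum zero. This class survives in the limit. ∎

Fix $v$, and let $H$ be the product of $D_v$ and the prime-to-$\ell$ part of $G_K^{\rm ab}$. Then $v$ splits completely in $F$. Every other finite place $v'$ has infinite local degree, by (1) and because the pro-$\ell$ part of $D_{v'}$ is infinite. So $\mathcal S(H)=\omega D_v^\perp$.

By (GW1), none of the cosets $\omega D_v^\perp$ contains another. By Chebotarev's theorem, their intersection is $\{\omega\}$. We have proved the following.

**Proposition 6.3.** *The minimal nonempty sets among the $\mathcal S(H)$ are exactly the cosets $\omega D_v^\perp$, one for each finite place $v$. Their intersection is $\{\omega\}$.*

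### 6.2. The case $m=1$

Let $\psi:G_K^{\rm ab}\to G_L^{\rm ab}$ be induced by $\tau$. By Lemma 6.1 and Proposition 6.3, for each $\ell$ as above, $\psi$ preserves the mod $\ell$ cyclotomic character. Moreover, there is a bijection $\varphi_\ell$ of finite places such that $\psi(D_v)$ and $D_{\varphi_\ell v}$ have the same prime-to-$\ell$ part.

For two primes $\ell,\ell'$, compare the Sylow subgroups at a third prime. By (1), this gives $\varphi_\ell=\varphi_{\ell'}$. Calling this bijection $\varphi$, we obtain
$$\psi(D_v)=D_{\varphi v}\qquad\text{for all finite }v.$$
The group $D_v$ is topologically finitely generated exactly in characteristic zero. So $K$ and $L$ are both number fields or both function fields.

*Number fields.* Proposition 3.1 gives $\psi=\sigma_*^u$. Then $\omega^u=\omega$, and $\omega$ has order $\ell-1$ for large $\ell$. So $u\equiv1\pmod{\ell-1}$ for all large $\ell$. Dirichlet's theorem gives $u=1$.

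*Function fields.* The torsion subgroup of $D_v$ determines the order of the residue field at $v$. The degrees of the places have greatest common divisor $1$, so the two constant fields have the same order $q$.

We have $\omega(g)=q^{\deg g}$, where $\deg:G_K^{\rm ab}\to\widehat{\mathbb Z}$. By Zsigmondy's theorem, every integer $n>6$ is the order of $q$ modulo some odd prime $\ell$. Hence $\psi$ preserves $\deg$. It therefore maps $C_K=\deg^{-1}(\mathbb Z)$ isomorphically onto $C_L$, and it maps $K_v^\times=D_v\cap C_K$ onto $L_{\varphi v}^\times$. Proposition 3.2 gives $\psi=\sigma_*$.

In both cases, any extension of $\sigma$ to $K^{\rm ab}$ induces $\psi$ by conjugation. This proves Theorem B for $m=1$.

### 6.3. The general case

**Lemma 6.4.** *Let $K'/K$ be a finite Galois extension with group $\Delta$, and put $A=G_{K'}^{\rm ab}$. A class in $H^1(\Delta,A)$ that vanishes on every cyclic subgroup is zero.*

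*Proof.* Class field theory gives $H^1(\Delta,C_{K'})=0$. For function fields, $A/C_{K'}\cong\widehat{\mathbb Z}/\mathbb Z$ is uniquely divisible, so $H^1(\Delta,A)=0$.

For number fields, $H^1(\Delta,A)$ injects into $H^2(\Delta,C_{K'}^0)$. Let $T\subset C_{K'}^0$ be the product of the unit circles at the complex places. The quotient $C_{K'}^0/T$ is uniquely divisible [AT, Ch. IX]. So $T$ and $C_{K'}^0$ have the same $H^2$ for every subgroup of $\Delta$.

The module $T$ is a direct sum of modules induced from archimedean decomposition groups, which are cyclic. By Shapiro's lemma, restriction to these groups is injective on $H^2(\Delta,T)$. ∎

Let $\tau$ be as in Theorem B. For a finite extension $F/K$ inside $K^{(m-1)}$, the group $G_F^{(2)}$ is the maximal metabelian quotient of $\mathrm{Gal}(K^{(m+1)}/F)$. Let $F^\tau/L$ be the extension corresponding to $F$ under $\tau$. By §6.2:

> $(*)$ The isomorphism $G_F^{\rm ab}\to G_{F^\tau}^{\rm ab}$ induced by $\tau$ comes from a unique field isomorphism $F\to F^\tau$.

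Let $K'/K$ be finite Galois inside $K^{(m-1)}$, with group $\Delta$, and let $\sigma'$ be the isomorphism given by $(*)$ for $K'$. Uniqueness gives $\sigma'g=\tau(g)\sigma'$ for $g\in\Delta$. In particular $\sigma'(K)=L$.

Extend $\sigma'$ to $\tilde\sigma:K^{(m)}\to L^{(m)}$, and consider the extension
$$1\to A=G_{K'}^{\rm ab}\to\mathcal G=\mathrm{Gal}(K'^{\rm ab}/K)\to\Delta\to1 .$$
The automorphism $\alpha(g)=\tilde\sigma^{-1}\tau(g)\tilde\sigma$ of $\mathcal G$ is the identity on $A$ and on $\Delta$. Hence $\alpha(g)=z(\bar g)g$ for a $1$-cocycle $z:\Delta\to A$.

Let $t\in\Delta$, and let $F$ be its fixed field. By $(*)$, the map that $\alpha$ induces on $G_F^{\rm ab}$ comes from an automorphism of $F$. This map is the identity on the image of $A$, which is open. By (1), the automorphism of $F$ fixes every finite place, so it is trivial.

Thus $z(t)$ lies in the closed commutator subgroup of $\mathrm{Gal}(K'^{\rm ab}/F)$, which is $(t-1)A$. So $z$ is a coboundary on $\langle t\rangle$. By Lemma 6.4, $z$ is a coboundary, and $\alpha$ is conjugation by an element of $A$. After modifying $\tilde\sigma$ by a lift of this element, $\tilde\sigma$ induces $\tau$ on $\mathcal G$.

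The isomorphisms $K^{(m)}\to L^{(m)}$ that carry $K$ onto $L$ form a finite union of $G_K^{(m)}$-torsors, hence a compact space. For each $K'$, those that induce $\tau$ on $\mathrm{Gal}(K'^{\rm ab}/K)$ form a nonempty closed subset. These subsets decrease as $K'$ grows, so they have a common point $\sigma_m$. Since $K^{(m)}$ is the union of the fields $K'^{\rm ab}$, this $\sigma_m$ induces $\tau$ on $G_K^{(m)}$. ∎
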